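\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}{{\bf Remark}}

\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\isom}{\mathop{\rm Isom}\nolimits}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cat}{\mathrm{CAT}(0)}
\newcommand{\Dm}{\Delta_{\mathrm{mod}}}

\title{Fixed-point property of random groups of arbitrary positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, at every positive density, a random group fixes a point in
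every Euclidean building whose dimension and Weyl group are bounded in
advance. The buildings may be exotic, non-discrete or locally infinite, and
the actions are arbitrary isometric actions. We also prove that a random
group has no linear representation with more than two elements in its image,
over any field, up to a dimension exponential in the length of the relations.
Hence it fixes a point in every symmetric space of nonpositive curvature up to
exponential dimension. The results hold for plain words and for reduced words.
\end{abstract}

\maketitle

\section{Introduction}

For a metric space $Y$, we say that a group $\Gamma$ has $F(Y)$ if every
isometric action of $\Gamma$ on $Y$ fixes a point. Among $\cat$ spaces,
symmetric spaces and Euclidean buildings are the targets of greatest interest
in rigidity theory, since a finitely generated linear group which fixes a
point in all of them is finite. Fixed-point theorems for random groups with
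such targets go back to Gromov \cite{Gromov2}. They were developed by Izeki,
Kondo and Nayatani \cite{IN, IKN, Izeki1} by comparing energies of equivariant
maps. That method also yields Property (T), so it needs many relations. In
this paper we show that, for symmetric spaces and Euclidean buildings, no
lower bound on the density is needed.

Fix $m\geq 2$, put $S=\{s_1^{\pm1},\dots,s_m^{\pm1}\}$, and let $F$ be the free
group on $s_1,\dots,s_m$. We treat two models at once. In the {\it plain
model}, $W_\eta$ is the set of all sequences of $\eta$ letters of $S$, and
$q=2m$. In the {\it reduced model}, $W_\eta$ is the set of reduced sequences,
and $q=2m-1$. In both cases $q^\eta\leq \#W_\eta\leq 2q^\eta$. For $0<d<1$ and
a fixed $c>1$, put
\begin{equation*}
 P(m,\eta,d)=\{P=(S,R)\mid R\subset W_\eta,\
   c^{-1}q^{d\eta}\leq \#R\leq c\,q^{d\eta}\},
\end{equation*}
and let $\Gamma_P$ be the group presented by $P$. A property holds {\it with
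high probability} if the proportion of $P\in P(m,\eta,d)$ satisfying it tends
to $1$ as $\eta\to\infty$. With high probability, $\Gamma_P$ is an infinite
hyperbolic group if $d<1/2$ in the reduced model, and if
$d<1-\frac12\log_{2m}(8m-4)$ in the plain model \cite{Gromov1, Ollivier}.

By a Euclidean building we mean one in the sense of Kleiner and Leeb
\cite{KL}. It is a complete $\cat$ space, and need not be simplicial, locally
compact or associated with an algebraic group. Its {\it Weyl group} is the
finite group of linear parts of its affine Weyl group. Let $\mathcal B_n$ be
the class of Euclidean buildings of dimension at most $n$ whose Weyl group has
order at most $n$. All simplicial Euclidean buildings and all Bruhat--Tits
buildings of a given dimension lie in a single class $\mathcal B_n$.

\begin{Theorem}\label{thm:building}
 Let $n\in\N$ and $0<d<1$. In either model,
 \begin{equation*}
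  \lim_{\eta\to\infty}
  \frac{\#\{P\in P(m,\eta,d)\mid \Gamma_P \text{ has } F(Y)
        \text{ for all } Y\in\mathcal B_n\}}{\#P(m,\eta,d)}=1 .
 \end{equation*}
\end{Theorem}

For actions which come from linear representations, the dimension may grow
exponentially with $\eta$. Call a homomorphism defined on $F$ or $\Gamma_P$
{\it degenerate} if it takes the same value on all letters of $S$. Its image
then has at most two elements. Such homomorphisms cannot be excluded, because
$\Gamma_P$ maps onto $\Z/2\Z$ when $\eta$ is even.

\begin{Theorem}\label{thm:linear}
 Let $0<d<1$. In either model, the following holds with high probability. For
 every field $\mathbb K$ and every $k\leq q^{d\eta/2}/\eta$, every
 homomorphism $\Gamma_P\longrightarrow \GL_k(\mathbb K)$ is degenerate.
\end{Theorem}

\begin{Corollary}\label{cor:symmetric}
 Let $0<d<1$. In either model, with high probability, $\Gamma_P$ has $F(Y)$
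 for every homogeneous Hadamard manifold $Y$ with
 $\dim Y\leq q^{d\eta/4}/\eta$. This includes all symmetric spaces of
 nonpositive curvature of such dimension.
\end{Corollary}

We compare these statements with earlier work. In the plain model, Izeki
\cite{Izeki1} obtained $F(Y)$ for all $\cat$ spaces whose Izeki--Nayatani
invariant satisfies $\delta(Y)\leq\delta<1$. He assumes $d>k/(2k+1)$ for an
integer $k>1/(1-\delta)$, so that $d>2/5$ in any case. We show in
\S\ref{sec:quotients} that $\delta(Y)$ tends to $1$ along Bruhat--Tits
buildings of growing dimension. For such buildings the required density
therefore tends to $1/2$. In the reduced model, the threshold for Property (T)
is $1/4$ by Ashcroft \cite{Ashcroft} and Oppenheim \cite{Oppenheim}. Our
theorems thus apply to groups which do not have Property (T).

We know of three earlier results of this kind which hold at all positive
densities. Dahmani, Guirardel and Przytycki \cite{DGP} proved the fixed-point
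property for simplicial trees. Munro \cite{Munro} proved it for $\cat$ cube
complexes of bounded dimension. Kozma and Lubotzky \cite{KoLu} excluded linear
representations of any fixed degree, which settles linear actions on
Bruhat--Tits buildings of fixed dimension. Theorem \ref{thm:building} extends
the first result from trees to buildings of every dimension. It covers exotic
buildings, buildings over arbitrary valued division rings and actions involving
field automorphisms, none of which need give a linear representation over a
field. Theorem \ref{thm:linear} replaces the fixed degree in the third result
by an exponential one.

Some restriction on $Y$ other than its dimension is necessary. In the reduced
model with $d<1/12$, random groups act geometrically on $2$-dimensional
$\mathrm{CAT}(-1)$ complexes \cite{Brown}. Some bound on $k$ is necessary in
Theorem \ref{thm:linear} as well, since these groups are linear for $d<1/6$ by
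the work of Ollivier--Wise and Agol (see \cite{KoLu}).

We should also say what is not proved here. The main question left open by
\cite{Izeki1} is whether, at some density at which $\Gamma_P$ is infinite, it
fixes a point in {\it every} complete $\cat$ space. We do not answer it, even
for the class of all Euclidean buildings with no bound on the dimension.

As in \cite{DGP}, we associate with an action a set of words so large that $R$
must meet it, and none of which acts trivially. The difficulty is that the
action depends on $R$. The main new step is Proposition \ref{prop:finite}. It
provides {\it finitely many} large sets of words such that every
fixed-point-free action of $F$, on any $\cat$ space of dimension at most $n$,
moves a point almost along geodesics under the words of one of these sets.
Buildings enter only when we pass from this local straightness to a global
estimate.

In \S\ref{sec:words} we introduce the sets of words we use. In
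\S\ref{sec:straight} we state Proposition \ref{prop:finite} and prove the
global estimate. The theorems are deduced in \S\ref{sec:proof} from
Propositions \ref{prop:count} and \ref{prop:finite}. These two propositions
are proved in \S\ref{sec:props}, after some preliminaries in
\S\ref{sec:prelim}. Random quotients and the invariant $\delta$ are discussed
in \S\ref{sec:quotients}.

\section{Sets of words which meet a random presentation}
\label{sec:words}

Conditionally on its cardinality, $R$ is a uniformly distributed subset of
$W_\eta$. Hence, if $A\subset W_\eta$ and $\#A\geq p\,\#W_\eta$, then
\begin{equation}\label{eq:miss}
 \mathbb P(R\cap A=\emptyset)\leq (1-p)^{c^{-1}q^{d\eta}}
 \leq\exp\left(-p\,c^{-1}q^{d\eta}\right).
\end{equation}
We apply this to two kinds of sets.

\begin{Definition}
 A {\it code of length} $t$ is a nonempty subset $C\subset W_t$, with $t\geq2$
 even, such that every concatenation of $N$ elements of $C$ belongs to
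 $W_{Nt}$, for every $N$. The code is {\it $\varepsilon$-large} if
 $\#C\geq q^{(1-\varepsilon)t}$.
\end{Definition}

The condition on concatenations is empty in the plain model. In the reduced
model it holds if the words of $C$ are cyclically reduced and all have the
same first letter and the same last letter.

\begin{Lemma}\label{lem:meet}
 Let $C$ be an $\varepsilon$-large code of length $t$, where $\varepsilon<d$.
 With high probability, $R$ contains a word $w_1\cdots w_Nz$, where
 $w_i\in C$, $N=\lfloor \eta/t\rfloor$, and $z$ has length less than $t$.
\end{Lemma}

\begin{proof}
 Each concatenation $w_1\cdots w_N$ can be completed to an element of
 $W_\eta$. So there are at least $q^{(1-\varepsilon)(\eta-t)}$ words of the
 required form, and \eqref{eq:miss} applies with
 $p=\frac12q^{-\varepsilon\eta-t}$.
\end{proof}

For a homomorphism $\rho\colon F\longrightarrow \GL_k(\mathbb K)$, put
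$Z_\eta(\rho)=\{w\in W_\eta\mid\rho(w)=1\}$. Thus $\rho$ factors through
$\Gamma_P$ if and only if $R\subset Z_\eta(\rho)$.

\begin{Lemma}\label{lem:proper}
 If $\rho$ is not degenerate and $\eta\geq 2$, then
 $\#Z_\eta(\rho)\leq(1-1/q)\,\#W_\eta$.
\end{Lemma}

\begin{proof}
 We first check that $\rho$ is not constant on $S\setminus\{b\}$ for any
 $b\in S$. Suppose it has the constant value $\gamma$ there. Since $m\geq2$,
 this set contains a letter and its inverse, so $\gamma=\gamma^{-1}$. It also
 contains $b^{-1}$, so $\rho(b)=\gamma$ and $\rho$ is degenerate.

 Now fix the first $\eta-1$ letters of a word. The homomorphism $\rho$ is not
 constant on the $q$ possible last letters, so at least one of them gives a
 word outside $Z_\eta(\rho)$.
\end{proof}

The next proposition will be proved in \S\ref{sec:count}.

\begin{Proposition}\label{prop:count}
 There is a constant $A=A(m)$ with the following property. For
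 $1\leq k\leq q^\eta$, the number of sets $Z_\eta(\rho)$, where $\mathbb K$
 ranges over all fields and $\rho$ over all homomorphisms
 $F\longrightarrow\GL_k(\mathbb K)$, is at most $\exp(Ak^2\eta)$.
\end{Proposition}

\section{Straight codes and Euclidean buildings}
\label{sec:straight}

All $\cat$ spaces in this paper are complete, and all actions are isometric.
The dimension of a $\cat$ space is its geometric dimension \cite{Kleiner}. For
a Euclidean building it is the dimension of an apartment. Given an action of
$F$ on $Y$, we write
\begin{equation*}
 D(x)=\max_{s\in S}d_Y(x,sx),\qquad x\in Y.
\end{equation*}

\begin{Definition}\label{def:straight}
 Let $\kappa>0$. A finite set $C$ of isometries of $Y$, or of words acting on
 $Y$, is {\it $\kappa$-straight at $x$ with length $L>0$} if
 \begin{equation}\label{eq:straight}
  |d_Y(x,ux)-L|<\kappa L,\qquad d_Y(x,uvx)>(2-\kappa)L
  \qquad\text{for all }u,v\in C .
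 \end{equation}
 Let $C$ be a code and $K\in\N$. The pair $(C,K)$ is {\it $\kappa$-straight}
 for an action of $F$ if there are $x$ and $L$ which satisfy
 \eqref{eq:straight} and $D(x)<KL$.
\end{Definition}

These conditions are invariant under rescaling of $Y$. Note that
\eqref{eq:straight} is required for {\it all} pairs in $C$. The following
proposition will be proved in \S\ref{sec:finite}.

\begin{Proposition}\label{prop:finite}
 Let $n\in\N$ and $0<\kappa,\varepsilon<1$. There is a finite family
 $\mathcal C$ of pairs $(C,K)$, in which each $C$ is an $\varepsilon$-large
 code, with the following property. If $F$ acts without fixed point on a
 $\cat$ space of dimension at most $n$, then some pair in $\mathcal C$ is
 $\kappa$-straight for this action.
\end{Proposition}

In a general $\cat$ space, a path which is almost straight at each corner may
turn slowly and close up. We now show that this does not happen for the paths
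given by a straight set of type-preserving isometries of a building.

Let $Y$ be a Euclidean building of dimension $n\geq1$ whose Weyl group fixes no
nonzero vector. The model chamber $\Dm$ is a spherical simplex with vertices
$\zeta_1,\dots,\zeta_n$, regarded as unit vectors in $\R^n$. They satisfy
$\langle\zeta_i,\zeta_j\rangle\geq0$. We use the following facts from
\cite[\S\S 4.1--4.4]{KL}.
\begin{itemize}
 \item Each oriented segment $xy$ has a {\it type} $\theta(xy)\in\Dm$, which is
  also the type of its subsegments. We have $\theta(yx)=\iota\theta(xy)$ for an
  isometric involution $\iota$ of $\Dm$. Asymptotic rays have the same type.
  Every segment lies in an apartment.
 \item The space of directions $\Sigma_x$ at $x$ is a spherical building with
  model chamber $\Dm$. Its type map $\theta\colon\Sigma_x\longrightarrow\Dm$ is
  $1$-Lipschitz, and the initial direction of $xy$ has type $\theta(xy)$.
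\end{itemize}
Every $\theta\in\Dm$ has a unique expression
$\theta=\sum_\zeta a_\zeta(\theta)\zeta$, where $\zeta$ runs over the vertices
and $a_\zeta(\theta)\geq0$. We have
\begin{equation}\label{eq:coeff}
 \langle\theta,\zeta\rangle\geq a_\zeta(\theta),\qquad
 \max_\zeta a_\zeta(\theta)\geq 1/n,\qquad
 a_{\iota\zeta}(\iota\theta)=a_\zeta(\theta).
\end{equation}
If $\xi\in\Sigma_x$ and $a_\zeta(\theta(\xi))>0$, then the smallest simplex
containing $\xi$ has a unique vertex of type $\zeta$. We denote it by
$v_\zeta(\xi)$.

\begin{Lemma}\label{lem:vertex}
 Let $\xi\in\Sigma_x$ satisfy $a_\zeta(\theta(\xi))>0$.
 \begin{enumerate}
  \item Every vertex $v$ of type $\zeta$ satisfies
   $\angle(\xi,v)\geq\angle(\theta(\xi),\zeta)$, with equality exactly for
   $v=v_\zeta(\xi)$.
  \item The map $v_\zeta$ is constant on every geodesic of $\Sigma_x$ along
   which $a_\zeta\circ\theta>0$.
  \item If $\xi'$ is antipodal to $\xi$, then $v_{\iota\zeta}(\xi')$ is
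   antipodal to $v_\zeta(\xi)$.
  \item If $v$ is antipodal to $v_\zeta(\xi)$, then
   $\angle(\xi,v)=\pi-\angle(\theta(\xi),\zeta)$.
 \end{enumerate}
\end{Lemma}

\begin{proof}
 Any two simplices of $\Sigma_x$ lie in an apartment, so we may work in the
 Coxeter complex and assume $\xi=\theta\in\Dm$.

 For (1), write $v=w\zeta$ with $w$ in the Weyl group. The vector
 $\zeta-w\zeta$ is a nonnegative combination of simple roots. Exactly one
 simple root $\alpha$ is not orthogonal to $\zeta$. If $w\zeta\neq\zeta$, then
 $\langle\zeta,\zeta-w\zeta\rangle>0$, so $\alpha$ has a positive coefficient.
 Since $\langle\theta,\alpha\rangle>0$, we get
 $\langle\theta,\zeta-w\zeta\rangle>0$.

 The set on which $a_\zeta\circ\theta>0$ is the disjoint union of the open
 stars of the vertices of type $\zeta$, which gives (2). Statements (3) and (4)
 hold because antipodes in a Coxeter complex are given by the map $-1$.
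\end{proof}

The passage to midpoints in the next proof, and the use of almost antipodal
directions, follow the local-to-global argument of Kapovich, Leeb and Porti
for Morse quasigeodesics \cite{KLP}.

\begin{Theorem}\label{thm:global}
 Let $Y$ be as above. There is $\kappa>0$, depending only on the Weyl group as
 a reflection group, with the following property. If a set $C$ of
 type-preserving isometries of $Y$ is $\kappa$-straight at $x$ with length $L$,
 then
 \begin{equation*}
  d_Y(x,w_1\cdots w_Nx)\geq\left(\frac{N-1}{4n}-2\right)L
  \qquad\text{for all }w_1,\dots,w_N\in C.
 \end{equation*}
\end{Theorem}

\begin{proof}
 Choose $0<\alpha<1$ so that each function $a_\zeta$ changes by at most
 $1/(4n)$ between points of $\Dm$ at distance at most $2\alpha$. Then choose
 $\kappa\leq1/4$ with the following property. If a Euclidean triangle has two
 sides of length between $(1-\kappa)/2$ and $(1+\kappa)/2$, and a third side of
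 length at least $1-2\kappa$, then the angles adjacent to the third side are at
 most $\alpha$.

 Put $x_i=w_1\cdots w_ix$, and let $p_i$ be the midpoint of $x_ix_{i+1}$ for
 $0\leq i\leq N-1$. By \eqref{eq:straight} and the triangle inequality,
 \begin{equation}\label{eq:mid}
  d_Y(p_{i-1},p_i)\geq(2-\kappa)L-(1+\kappa)L=(1-2\kappa)L\geq L/2 .
 \end{equation}
 Let $e_i^+$, $e_i^-$, $\xi_i^+$ and $\xi_i^-$ be the directions at $p_i$
 towards $x_{i+1}$, $x_i$, $p_{i+1}$ and $p_{i-1}$ respectively, whenever these
 points are defined. The directions $e_i^+$ and $e_i^-$ are antipodal. The
 $\cat$ inequality for the triangles $(p_{i-1},x_i,p_i)$ gives
 \begin{equation}\label{eq:angles}
  \angle(\xi_i^+,e_i^+)\leq\alpha,\qquad\angle(\xi_i^-,e_i^-)\leq\alpha .
 \end{equation}

 By \eqref{eq:angles}, $\theta(p_0p_1)$ is within $\alpha$ of both
 $\theta(x_0x_1)$ and $\theta(x_1x_2)$. This applies to every choice of
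 $w_1,w_2\in C$, and the elements of $C$ preserve types. Hence the types of the
 segments from $x$ to $ux$, for $u\in C$, are pairwise within $2\alpha$. By
 \eqref{eq:coeff} there is thus a vertex $\zeta$ such that
 $a_\zeta(\theta(x_ix_{i+1}))\geq3/(4n)$ for all $i$.

 It follows that $a_\zeta\circ\theta\geq1/(2n)$ on the geodesic from $e_i^+$ to
 $\xi_i^+$, and that $a_{\iota\zeta}\circ\theta\geq1/(2n)$ on the geodesic from
 $e_i^-$ to $\xi_i^-$. Put $v_i^+=v_\zeta(e_i^+)$ and
 $v_i^-=v_{\iota\zeta}(e_i^-)$. By Lemma \ref{lem:vertex}(2) and (3),
 \begin{equation*}
  v_\zeta(\xi_i^+)=v_i^+,\qquad v_{\iota\zeta}(\xi_i^-)=v_i^-,\qquad
  \angle(v_i^+,v_i^-)=\pi .
 \end{equation*}

 In an apartment containing $x_{N-1}x_N$, take the ray from $p_{N-1}$ with
 initial direction $v_{N-1}^+$. Let $\omega$ be its endpoint and $b$ its
 Busemann function. The function $b$ is convex and $1$-Lipschitz. Its
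 derivative at a point $y$ in a direction $\xi$ is $-\cos\angle(\xi,v)$, where
 $v$ is the direction from $y$ to $\omega$. This direction $v$ always has type
 $\zeta$.

 We claim that the direction from $p_i$ to $\omega$ is $v_i^+$ for every $i$.
 This holds for $i=N-1$. Assume it for some $i\geq1$, and put
 $\beta=\angle(\theta(p_{i-1}p_i),\zeta)$. By \eqref{eq:coeff},
 $\cos\beta\geq1/(2n)$. By Lemma \ref{lem:vertex}(4),
 $\angle(\xi_i^-,v_i^+)=\pi-\beta$. So $b$ has initial slope $\cos\beta$ along
 the segment from $p_i$ to $p_{i-1}$. By convexity the slope is at least
 $\cos\beta$ on the whole segment. This has two consequences. First, by
 \eqref{eq:mid},
 \begin{equation}\label{eq:increment}
  b(p_{i-1})-b(p_i)\geq\frac{L}{4n}.
 \end{equation}
 Second, the derivative of $b$ at $p_{i-1}$ in the direction $\xi_{i-1}^+$ is at
 most $-\cos\beta$. Hence the direction $v$ from $p_{i-1}$ to $\omega$ satisfies
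 $\angle(\xi_{i-1}^+,v)\leq\beta$. Lemma \ref{lem:vertex}(1) now gives
 $v=v_{i-1}^+$, which proves the claim.

 Summing \eqref{eq:increment}, we obtain $d_Y(p_0,p_{N-1})\geq(N-1)L/(4n)$.
 Since $d_Y(x_0,p_0)+d_Y(p_{N-1},x_N)\leq2L$, the theorem follows.
\end{proof}

\section{Proofs of Theorems \ref{thm:building} and \ref{thm:linear}}
\label{sec:proof}

In this section we assume Propositions \ref{prop:count} and \ref{prop:finite}.

\begin{proof}[Proof of Theorem \ref{thm:linear}]
 Put $k=\lfloor q^{d\eta/2}/\eta\rfloor$. A representation of smaller degree
 may be regarded as one of degree $k$. For a fixed non-degenerate $\rho$, Lemma
 \ref{lem:proper} and \eqref{eq:miss} give
 \begin{equation*}
  \mathbb P(R\subset Z_\eta(\rho))\leq\exp\left(-q^{d\eta}/(cq)\right).
 \end{equation*}
 By Proposition \ref{prop:count}, the probability that $\Gamma_P$ has a
 non-degenerate representation of degree $k$ over some field is at most
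 \begin{equation*}
  \exp\left(Ak^2\eta-\frac{q^{d\eta}}{cq}\right)
  \leq\exp\left(\Big(\frac A\eta-\frac1{cq}\Big)q^{d\eta}\right),
 \end{equation*}
 which tends to $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:symmetric}]
 Write $Y=\R^j\times Y'$, where $Y'$ has no Euclidean de Rham factor. Then
 $\isom(Y)=\isom(\R^j)\times\isom(Y')$, and the identity component of the Lie
 group $\isom(Y')$ is transitive on $Y'$. An element in the kernel of the
 adjoint representation of $\isom(Y')$ commutes with this component, so its
 displacement function is constant. Since $Y'$ has no Euclidean factor, such an
 element is trivial \cite[II.6.15]{BH}. Therefore $\isom(Y)$ embeds in
 $\GL_k(\R)$ with $k\leq(\dim Y+1)^2$, and this is at most $q^{d\eta/2}/\eta$
 for large $\eta$. By Theorem \ref{thm:linear}, every action of $\Gamma_P$ on
 $Y$ has finite image, and thus a fixed point.
\end{proof}

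\begin{proof}[Proof of Theorem \ref{thm:building}]
 Only finitely many reflection groups occur as Weyl groups in $\mathcal B_n$.
 Choose $\kappa$ so that Theorem \ref{thm:global} holds for all those which fix
 no nonzero vector. Let $\mathcal C$ be the family given by Proposition
 \ref{prop:finite} for $n$, $\kappa$ and $\varepsilon=d/2$. By Lemma
 \ref{lem:meet} and Theorem \ref{thm:linear}, the following hold with high
 probability.
 \begin{enumerate}
  \item[(a)] For each $(C,K)\in\mathcal C$, the set $R$ contains a word
   $w_1\cdots w_Nz$ as in Lemma \ref{lem:meet}.
  \item[(b)] Every homomorphism $\Gamma_P\longrightarrow\GL_{n+1}(\R)$ is
   degenerate.
 \end{enumerate}
 We also take $\eta$ so large that, for each $(C,K)\in\mathcal C$ with $C$ of
 length $t$,
 \begin{equation}\label{eq:eta}
  \frac{\lfloor\eta/t\rfloor-1}{4n}-2>tK .
 \end{equation}

 Let $\Gamma_P$ act on $Y\in\mathcal B_n$. By \cite[\S4.9]{KL}, $Y$ splits
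 canonically as $\R^j\times Y'$, where $Y'$ is a point or carries a building
 structure with thick Tits boundary. The Weyl group of this structure is a
 subgroup of that of $Y$ and fixes no nonzero vector. The action preserves the
 splitting. By (b), it has finite image on $\R^j$, so it fixes a point there.

 Suppose that it has no fixed point in $Y'$. The chambers of a thick spherical
 building are determined by its metric. Hence each isometry of $Y'$ acts on
 types through an isometry of $\Dm$. This gives a homomorphism from $\Gamma_P$
 to the group of permutations of the at most $n$ vertices of $\Dm$, and it is
 degenerate by (b). In particular, words of even length preserve types.

 Regard the action on $Y'$ as an action of $F$. By Proposition
 \ref{prop:finite}, some $(C,K)\in\mathcal C$ is $\kappa$-straight, say at $x$
 with length $L$. Take the relation $w_1\cdots w_Nz$ given by (a). Since the
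 length $t$ of $C$ is even, Theorem \ref{thm:global} applies, and
 \begin{equation*}
  \left(\frac{N-1}{4n}-2\right)L\leq d_Y(x,w_1\cdots w_Nx)=d_Y(x,z^{-1}x)
  \leq tD(x)<tKL .
 \end{equation*}
 This contradicts \eqref{eq:eta}. Thus $\Gamma_P$ fixes a point of $Y'$, and
 hence a point of $Y$.
\end{proof}

\section{Preliminaries on ultralimits and random walks}
\label{sec:prelim}

\subsection{Ultralimits}

An ultralimit of $\cat$ spaces is a $\cat$ space \cite[II.3]{BH}. If the spaces
have dimension at most $n$, then so does the ultralimit
\cite[Proposition 6]{IK}. The dimension does not increase on passing to a
closed convex subset, and $\dim(Z\times\R)=\dim Z+1$. Suppose $F$ acts on
pointed spaces $(Y_j,x_j)$ and $D(x_j)$ is bounded. Then $F$ acts on the
ultralimit.

The conditions in Definition \ref{def:straight} are finitely many strict
inequalities between distances. Hence, if $(C,K)$ is $\kappa$-straight for the
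limit action, it is $\kappa$-straight for the action on $Y_j$ for almost every
$j$ with respect to the ultrafilter.

The next two lemmas are known. The first is the rescaling argument used in
\cite{Gromov2}, and the second is taken from \cite[\S2.1]{HIJKW}.

\begin{Lemma}\label{lem:rescale}
 If $F$ acts on $Y$ without fixed point and $j\in\N$, there is $x\in Y$ such
 that $D(y)\geq D(x)/2>0$ whenever $d_Y(x,y)\leq jD(x)$.
\end{Lemma}

\begin{proof}
 Otherwise there is a sequence $y_i$ with $D(y_{i+1})<D(y_i)/2$ and
 $d_Y(y_i,y_{i+1})\leq jD(y_i)$. It converges to a fixed point.
\end{proof}

\begin{Lemma}\label{lem:split}
 Suppose that $F$ acts on $Y$ and fixes a point of the boundary $\partial Y$.
 Then $F$ acts on an ultralimit of $Y$, taken without rescaling, and preserves
 a closed convex subset $Z\times\R$. The action on this subset preserves the
 splitting and is by translations on $\R$.
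\end{Lemma}

\begin{proof}
 Let $\sigma$ be a ray to the fixed point. For each $g\in F$, the distance
 $d_Y(\sigma(r),g\sigma(r))$ is bounded in $r\geq0$. So $F$ acts on the
 ultralimit of $(Y,\sigma(j))$. There $\sigma$ converges to a line $\ell$, and
 $d(\ell(r),g\ell(r))$ is bounded in $r\in\R$. The union of the lines parallel
 to $\ell$ is therefore invariant, and it splits as $Z\times\R$
 \cite[II.2.14]{BH}. The group preserves the orientation of these lines.
\end{proof}

\begin{Lemma}\label{lem:local}
 For $j\in\N$ and $\kappa>0$ there is $\beta>0$ with the following property.
 If points $y_0,\dots,y_j$ of a $\cat$ space satisfy
 $|d(y_i,y_{i+1})-1|<\beta$ and $d(y_{i-1},y_{i+1})>2-\beta$ for all $i$, then
 $d(y_0,y_j)>j-\kappa$.
\end{Lemma}

\begin{proof}
 Otherwise an ultralimit contains points with $d(y_i,y_{i+1})=1$,
 $d(y_{i-1},y_{i+1})=2$ and $d(y_0,y_j)<j$. The path through them is a local
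 geodesic of length $j$, hence a geodesic. This is a contradiction.
\end{proof}

\subsection{Drift}

Let $F$ act on $Y$, and let $\nu$ be a finitely supported probability measure
on $F$. Let $g_T$ be a product of $T$ independent elements with law $\nu$. By
the subadditive ergodic theorem, $d_Y(x,g_Tx)/T$ converges almost surely to a
constant $\lambda\geq0$, called the {\it drift} of $\nu$. We use the following
theorem of Izeki, in the form in which it is quoted in \cite[\S2.3]{HIJKW}.

\begin{Theorem}[{\cite[Theorem A]{Izeki2}}]\label{thm:izeki}
 Let a finitely generated group act on a complete $\cat$ space $Y$ of finite
 dimension. Suppose that a symmetric generating probability measure with finite
 second moment has drift $0$. Then the group fixes a point of $\partial Y$ or
 preserves a flat subspace of $Y$.
\end{Theorem}

Here the flat subspace may be a single point.

\section{Proofs of Propositions \ref{prop:count} and \ref{prop:finite}}
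\label{sec:props}

\subsection{Proof of Proposition \ref{prop:count}}
\label{sec:count}

We count zero patterns of polynomials by the method of R\'onyai, Babai and
Ganapathy \cite{RBG}. The pigeonhole argument which treats all fields at once
is due to Nelson \cite{Nelson}.

For each $s\in S$, let $X_s$ be a $k\times k$ matrix of variables. There are
$M=2mk^2$ variables in all. For $w\in W_\eta$, let $X_w$ be the corresponding
product, and list the entries of all the matrices $X_w-1$ as
$f_1,\dots,f_N$. Then $N\leq2q^\eta k^2$. Each $f_i$ is an integer polynomial
of degree at most $\eta$, and the absolute values of its coefficients have sum
at most $2k^\eta$.

Call $I\subset\{1,\dots,N\}$ a {\it pattern} if there are a field $\mathbb K$
and a point $u_I\in\mathbb K^M$ such that $I=\{i\mid f_i(u_I)\neq0\}$. Each set
$Z_\eta(\rho)$ is determined by a pattern. So it suffices to bound the number
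$h$ of patterns.

Put $g_I=\prod_{i\in I}f_i$. For patterns $I$ and $J$, we have $g_J(u_I)\neq0$
if and only if $J\subset I$. We claim that there is no relation
$\sum_I\epsilon_Ig_I=0$ with $\epsilon_I\in\{0,\pm1\}$ not all zero. Indeed,
choose $I$ minimal under inclusion among the patterns with $\epsilon_I\neq0$.
Evaluating the relation at $u_I$ gives $\pm g_I(u_I)=0$, which is false.

Thus the $2^h$ sums of subfamilies of the $g_I$ are distinct. They involve at
most $B=(N\eta+1)^M$ monomials. Their coefficients are integers of absolute
value at most $hH$, where $H=(2k^\eta)^N$. Hence $2^h\leq(2hH+1)^B$. Since
$h\leq2^N$, we get
\begin{equation*}
 h\leq(N\eta+1)^M\log_2\left(2^{N+1}H+1\right).
\end{equation*}
As $k\leq q^\eta$, we have $N\leq2q^{3\eta}$. So $\log h\leq Ak^2\eta$ for a
constant $A$ depending only on $m$. \qed

\subsection{Proof of Proposition \ref{prop:finite}}
\label{sec:finite}

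Fix $\kappa$ and $\varepsilon$. Let $\mathbb M$ be the free monoid on $S$ in the
plain model, and let $\mathbb M=F$ in the reduced model. Write $|w|$ for the
length of $w\in\mathbb M$, meaning the reduced length in the second case. We
first show that it is enough to find large straight subsets of $\mathbb M$.

\begin{Lemma}\label{lem:extract}
 Let $F$ act on $Y$. Suppose that, for arbitrarily large $t$, there is a set
 $\mathcal W\subset\mathbb M$ which is $\kappa$-straight at some point, consists
 of elements of even length at most $t$, and satisfies
 $\#\mathcal W\geq q^{(1-\varepsilon/4)t}$. Then some $\varepsilon$-large code
 is $\kappa$-straight at some point.
\end{Lemma}

\begin{proof}
 Nonempty subsets of a straight set are straight, and no element of a straight
 set acts trivially. In the plain model, it suffices to take the elements of
 $\mathcal W$ of the most frequent length.

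 In the reduced model, write each $w\in\mathcal W$ as a reduced word $pvp^{-1}$
 with $v$ cyclically reduced. The number of elements of length at most $t$ with
 $|p|=i$ is $O(q^{t-i})$. So, for large $t$, at least half of the elements of
 $\mathcal W$ have $|p|<\varepsilon t/3$. Sort them according to $p$, the length
 of $v$, and the first and last letters of $v$. There are
 $O(tq^{\varepsilon t/3})$ classes. Since $\frac14+\frac13<1$, one class has at
 least $q^{(1-\varepsilon)t}$ elements when $t$ is large. The corresponding
 words $v$ form an $\varepsilon$-large code. If $\mathcal W$ is straight at
 $x$, this code is straight at $p^{-1}x$.
\end{proof}

In the next lemma we insert one fixed word between random ones. This turns a
statement about most pairs into a statement about all pairs.

\begin{Lemma}\label{lem:insert}
 Let $F$ act on a $\cat$ space $Y$, and let $x\in Y$. Let $\nu$ be a finitely
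 supported probability measure on $\mathbb M$ with drift $\lambda>0$, and let
 $k\in\N$. For every sufficiently large $T$, there are an element $a$ in the
 support of $\nu^{*T}$ and a subset $\mathcal G$ of the support of $\nu^{*kT}$
 such that $\nu^{*kT}(\mathcal G)\geq1/2$ and $a\mathcal G$ is
 $\kappa$-straight at $x$.
\end{Lemma}

\begin{proof}
 Choose $\beta<\kappa$ so that Lemma \ref{lem:local} holds for $j=k+1$ and for
 $j=2k+2$. Call a pair $(u,v)$ {\it good} if $d_Y(x,ux)$ and $d_Y(x,vx)$ both
 differ from $\lambda T$ by less than $\beta\lambda T$, and
 $d_Y(x,uvx)>(2-\beta)\lambda T$. If $u$ and $v$ are independent with law
 $\nu^{*T}$, then $uv$ has law $\nu^{*2T}$. So $(u,v)$ is good with probability
 tending to $1$ as $T\to\infty$.

 Let $a,u_1,\dots,u_k$ be independent with law $\nu^{*T}$. For large $T$, the
 pairs
 \begin{equation*}
  (a,u_1),\ (u_1,u_2),\ \dots,\ (u_{k-1},u_k),\ (u_k,a)
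 \end{equation*}
 are all good with probability at least $1/2$. Fix a value of $a$ for which the
 conditional probability is at least $1/2$. Let $\mathcal G$ be the set of
 products $u_1\cdots u_k$ for which all these pairs are good.

 If $w,w'\in a\mathcal G$, then $ww'$ is a product of $2k+2$ factors in which
 every two consecutive factors form a good pair. Lemma \ref{lem:local} and the
 triangle inequality give \eqref{eq:straight} with $L=(k+1)\lambda T$.
\end{proof}

\begin{Lemma}\label{lem:cases}
 Let $F$ act on a $\cat$ space $Y$. Assume one of the following.
 \begin{enumerate}
  \item The uniform measure on $S$ has positive drift.
  \item There are $x\in Y$ and a nonzero homomorphism
   $\chi\colon F\longrightarrow\R$ such that $|\chi(g)|\leq d_Y(x,gx)$ for all
   $g\in F$.
  \item The space $Y$ is a finite-dimensional Euclidean space, and $F$ fixes no
   point.
 \end{enumerate}
 Then some $\varepsilon$-large code is $\kappa$-straight at some point of $Y$.
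\end{Lemma}

\begin{proof}
 In each case we verify the hypothesis of Lemma \ref{lem:extract}. Whenever we
 use Lemma \ref{lem:insert}, we take $T$ even. The elements of $a\mathcal G$
 then have even length.

 (1) Apply Lemma \ref{lem:insert} to the uniform measure $\nu$ on $S$. In the
 plain model, $a\mathcal G$ consists of at least $q^{kT}/2$ words of length
 $(k+1)T$. This suffices when $k$ is large.

 In the reduced model, $\nu^{*kT}$ is uniform on each sphere of $F$. The reduced
 length of the simple random walk grows with speed $(m-1)/m\geq1/2$. So, for
 large $T$, the ball of radius $kT/4$ has measure less than $1/4$. Hence there
 is $r\geq kT/4$ such that $\mathcal G$ contains at least a quarter of the
 sphere of radius $r$. Then $a\mathcal G$ contains at least $q^r/4$ elements of
 length at most $r+T\leq(1+4/k)r$. Again this suffices when $k$ is large.

 (2) Choose $s\in S$ with $\chi(s)>0$, and a large even number $t_0$. Consider
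 the words $u\in W_{t_0-2}$ whose first and last letters are different from
 $s^{\pm1}$. There are at least $q^{t_0-4}$ of them. This set is invariant under
 inversion, so at least half of its elements satisfy $\chi(u)\geq0$. The
 corresponding words $sus$ form a code $C_0$ on which $\chi>0$, and
 $\#C_0\geq q^{t_0-5}$.

 The uniform measure $\nu$ on $C_0$ has positive drift, because
 $d_Y(x,gx)\geq\chi(g)$. Distinct sequences of $kT$ words of $C_0$ have distinct
 products in $\mathbb M$. So Lemma \ref{lem:insert} gives a straight set of at
 least $\frac12q^{(t_0-5)kT}$ elements of length $(k+1)Tt_0$. This suffices when
 $t_0$ and $k$ are large.

 (3) Write $gy=A(g)y+b(g)$, where $A(g)$ is orthogonal. Fix $\beta=\kappa/20$.
 The subgroup $F_0$ of elements of even length has unbounded orbits, since $F$
 does. Choose a finite subset of $F_0$ whose linear parts are $\beta$-dense in
 $A(F_0)$. Multiplying an element of $F_0$ with very large translation part by a
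 suitable element of this finite set, we obtain $g\in F_0$ with
 \begin{equation*}
  \|A(g)-1\|\leq\beta,\qquad L:=|b(g)|>0 .
 \end{equation*}
 We represent $g$ by a fixed element of $\mathbb M$.

 For $u\in W_r$ we have $|b(u)|=O(r)$. So $W_r$ can be divided into polynomially
 many classes, in each of which $\|A(u)-A(v)\|\leq\beta$ and
 $|b(u)-b(v)|\leq\beta L$. Let $Q$ be a largest class. Then $\#Q\geq q^r/r^{O(1)}$.
 Put $\mathcal W=\{u^{-1}vg\mid u,v\in Q\}$. Every $w\in\mathcal W$ has even
 length at most $2r+|g|$, and satisfies
 \begin{equation*}
  \|A(w)-1\|\leq2\beta,\qquad|b(w)-b(g)|\leq2\beta L .
 \end{equation*}
 Since $b(ww')=b(w)+A(w)b(w')$, we get $|b(ww')-2b(g)|\leq6\beta L$ for all
 $w,w'\in\mathcal W$. Thus $\mathcal W$ is $\kappa$-straight at the origin.

 It remains to count. In the plain model, $\#\mathcal W=(\#Q)^2$. In the reduced
 model, put $j=\lceil\sqrt r\rceil$. At most $\#Q\cdot q^{r-j}$ pairs $(u,v)$
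 have a common prefix of length $j$. For large $r$ this is less than half of all
 pairs. Among the remaining pairs, at most $2q^j$ give any one element
 $u^{-1}v$. In both models, $\#\mathcal W\geq q^{2r-o(r)}$, as required.
\end{proof}

We can now finish the proof of Proposition \ref{prop:finite}. Let $\mathcal A$
be the class of actions of $F$ on $\cat$ spaces of dimension at most $n$ with
the following two properties:
\begin{itemize}
 \item $\inf D>0$;
 \item no $\varepsilon$-large code is $\kappa$-straight at any point.
\end{itemize}
A code which is straight at a point gives a straight pair $(C,K)$ for large
$K$. So, by \S\ref{sec:prelim}, the class $\mathcal A$ is closed under the
ultralimits in Lemma \ref{lem:split}. It is also closed under restriction to
nonempty invariant closed convex subsets.

Suppose that the proposition is false. There are countably many pairs $(C,K)$
with $C$ an $\varepsilon$-large code, and we enumerate them. For each $j$ there
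is a fixed-point-free action on a space $Y_j$ of dimension at most $n$ for which
none of the first $j$ pairs is $\kappa$-straight. Choose $x_j\in Y_j$ by Lemma
\ref{lem:rescale}, and rescale $Y_j$ so that $D(x_j)=1$. On the ultralimit of
$(Y_j,x_j)$ we have $D\geq1/2$, and no pair is $\kappa$-straight. Hence
$\mathcal A$ is not empty.

Take an action in $\mathcal A$ on a space $Y$ of least possible dimension. By
Lemma \ref{lem:cases}(1), the uniform measure on $S$ has drift $0$. By Lemma
\ref{lem:cases}(3), there is no invariant flat. So, by Theorem
\ref{thm:izeki}, $F$ fixes a point of $\partial Y$. Lemma \ref{lem:split} then
gives an action in $\mathcal A$ on a space $Z\times\R$ of dimension at most
$\dim Y$.

The translations on the factor $\R$ define a homomorphism
$\chi\colon F\longrightarrow\R$ with $|\chi(g)|\leq d(x,gx)$ for all $x$. By
Lemma \ref{lem:cases}(2), $\chi=0$. Therefore $Z\times\{0\}$ is invariant, and
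the action on it belongs to $\mathcal A$. But $\dim Z<\dim Y$, which
contradicts the choice of $Y$. This proves Proposition \ref{prop:finite}. \qed

\begin{Remark}
 The family $\mathcal C$ is obtained by compactness. The proof therefore gives
 no explicit rate at which $n$ may grow with $\eta$ in Theorem
 \ref{thm:building}.
\end{Remark}

\section{Random quotients}
\label{sec:quotients}

Let $\Gamma$ be any group generated by $S$. For $P=(S,R)$, let $\Gamma'_P$ be
the quotient of $\Gamma$ by the normal closure of the image of $R$. Since
$\Gamma'_P$ is a quotient of $\Gamma_P$, our results give the following
statement, uniformly in $\Gamma$.

\begin{Theorem}
 Let $n\in\N$ and $0<d<1$. In either model, the following hold with high
 probability for every group $\Gamma$ generated by $S$.
 \begin{enumerate}
  \item $\Gamma'_P$ has $F(Y)$ for all $Y\in\mathcal B_n$.
  \item $\Gamma'_P$ has $F(Y)$ for all homogeneous Hadamard manifolds $Y$ of
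   dimension at most $q^{d\eta/4}/\eta$.
  \item Every linear representation of $\Gamma'_P$ of degree at most
   $q^{d\eta/2}/\eta$, over any field, has at most two elements in its image.
 \end{enumerate}
\end{Theorem}

Ollivier \cite{Ollivier} proved that, if $\Gamma$ is non-elementary hyperbolic
and torsion-free, then $\Gamma'_P$ is non-elementary hyperbolic with high
probability at all sufficiently small densities. The theorem applies at every
such density.

We close by proving the statement on the invariant $\delta$ made in the
introduction. For a connected regular graph $G$ and a $\cat$ space $Y$, Wang's
invariant $\lambda_1(G,Y)$ is the infimum, over nonconstant maps $f$ from the
vertex set to $Y$, of
\begin{equation*}
 \frac{\frac12\,\mathbb E_{\{u,v\}}\,d_Y(f(u),f(v))^2}
      {\mathbb E_u\,d_Y(f(u),\mathrm{bar}(f))^2}.
\end{equation*}
Here the averages are taken over edges and over vertices, and
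$\mathrm{bar}(f)$ is the barycenter. By \cite[Proposition 6.3]{IN},
\begin{equation}\label{eq:IN}
 \lambda_1(G,Y)\geq(1-\delta(Y))\,\lambda_1(G),
\end{equation}
where $\lambda_1(G)$ is the first nonzero eigenvalue of the normalized
Laplacian.

\begin{Proposition}
 Let $p$ be a prime and $k\geq2$. The Bruhat--Tits building $Y$ of
 $\mathrm{PGL}_{2k}(\Q_p)$ satisfies $\delta(Y)\geq1-4/k$.
\end{Proposition}

\begin{proof}
 Let $G$ be the graph whose vertices are the $k$-dimensional subspaces of
 $\mathbb F_p^{2k}$, two of them being adjacent if they meet in dimension $k-1$.
 Write $[j]=(p^j-1)/(p-1)$. The two largest adjacency eigenvalues of $G$ are
 $p[k]^2$ and $p^2[k-1]^2-1$ \cite[\S9.3]{BCN}. Since $[k]\geq p[k-1]$, we get
 $\lambda_1(G)\geq1-1/p\geq1/2$.

 Let $o\in Y$ be the class of the lattice $\Z_p^{2k}$. Each vertex $U$ of $G$
 determines a neighbour $f(U)$ of $o$. The barycenter of $f$ is fixed by
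 $\GL_{2k}(\Z_p)$, so it is $o$. If $U$ and $U'$ are adjacent, then $o$, $f(U)$
 and $f(U')$ lie in an apartment. We may identify this apartment with the
 hyperplane of $\R^{2k}$ on which the coordinates sum to zero, with origin $o$.
 Then $f(U)$ and $f(U')$ are vectors with entries $\pm1/2$ which differ in
 exactly two coordinates. Thus $d_Y(o,f(U))^2=k/2$ and $d_Y(f(U),f(U'))^2=2$.
 It follows that $\lambda_1(G,Y)\leq2/k$, and \eqref{eq:IN} gives the assertion.
\end{proof}

Thus no class of spaces with $\delta(Y)\leq\delta<1$ contains all Bruhat--Tits
buildings, even for a fixed prime. A fixed-point theorem for $\Gamma_P$ on
buildings of all dimensions at once would need an argument different both from
that of \cite{Izeki1} and from ours.

\begin{thebibliography}{99}

\bibitem{Ashcroft} C.~J.~Ashcroft, {\it Random groups do not have Property (T)
at densities below $1/4$}, preprint, 2022.

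\bibitem{BH} M.~R.~Bridson and A.~Haefliger, {\it Metric spaces of non-positive
curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem{BCN} A.~E.~Brouwer, A.~M.~Cohen and A.~Neumaier, {\it Distance-regular
graphs}, Springer, 1989.

\bibitem{Brown} S.~Brown, {\it $\mathrm{CAT}(-1)$ metrics on small cancellation
groups}, preprint, 2016.

\bibitem{DGP} F.~Dahmani, V.~Guirardel and P.~Przytycki, {\it Random groups do
not split}, Math. Ann. 349 (2011), 657--673.

\bibitem{Gromov1} M.~Gromov, {\it Asymptotic invariants of infinite groups},
London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{Gromov2} M.~Gromov, {\it Random walk in random groups}, Geom. Funct.
Anal. 13 (2003), 73--146.

\bibitem{HIJKW} J.~Hou, H.~Izeki, R.~Ji, A.~Karlsson and Y.~Wu, {\it Torsion
subgroups and fixed-point rigidity in $\cat$ geometry}, arXiv:2603.26158.

\bibitem{Izeki1} H.~Izeki, {\it Fixed-point property of random quotients by
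plain words}, arXiv:1210.0088.

\bibitem{Izeki2} H.~Izeki, {\it Isometric group actions with vanishing rate of
escape on $\cat$ spaces}, Geom. Funct. Anal. 33 (2023), 170--244.

\bibitem{IK} H.~Izeki and A.~Karlsson, {\it Torsion groups of subexponential
growth cannot act on finite-dimensional $\cat$-spaces without a fixed point},
Comment. Math. Helv.

\bibitem{IKN} H.~Izeki, T.~Kondo and S.~Nayatani, {\it $N$-step energy of maps
and fixed-point property of random groups}, arXiv:1210.5829.

\bibitem{IN} H.~Izeki and S.~Nayatani, {\it Combinatorial harmonic maps and
discrete-group actions on Hadamard spaces}, Geom. Dedicata 114 (2005),
147--188.

\bibitem{KLP} M.~Kapovich, B.~Leeb and J.~Porti, {\it Morse actions of discrete
groups on symmetric spaces}, arXiv:1403.7671.

\bibitem{Kleiner} B.~Kleiner, {\it The local structure of length spaces with
curvature bounded above}, Math. Z. 231 (1999), 409--456.

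\bibitem{KL} B.~Kleiner and B.~Leeb, {\it Rigidity of quasi-isometries for
symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997),
115--197.

\bibitem{KoLu} G.~Kozma and A.~Lubotzky, {\it Linear representations of random
groups}, Bull. Math. Sci. 9 (2019).

\bibitem{Munro} Z.~Munro, {\it Random groups are not $n$-cubulated}, preprint,
2024.

\bibitem{Nelson} P.~Nelson, {\it Almost all matroids are nonrepresentable},
Bull. Lond. Math. Soc. 50 (2018), 245--248.

\bibitem{Ollivier} Y.~Ollivier, {\it Sharp phase transition theorems for
hyperbolicity of random groups}, Geom. Funct. Anal. 14 (2004), 595--679.

\bibitem{Oppenheim} I.~Oppenheim, {\it The property (T) threshold for random
groups and Banach fixed point properties}, arXiv:2609.21255.

\bibitem{RBG} L.~R\'onyai, L.~Babai and M.~K.~Ganapathy, {\it On the number of
zero-patterns of a sequence of polynomials}, J. Amer. Math. Soc. 14 (2001),
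717--735.

\end{thebibliography}

\end{document}
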